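\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}\def\A{{\mathbb A}}
\def\cO{{\mathcal O}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\Tr{\mathrm{Tr}}\def\Ind{\mathrm{Ind}}\def\ad{\mathrm{ad}}
\def\Fr{\mathrm{Fr}}\def\Sp{\mathrm{Sp}\,}\def\hot{\mathbin{\widehat\otimes}}
\begin{document}

\title[The motives of van Geemen--Top]{Automorphy of all the rank three motives of van Geemen--Top}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The construction of van Geemen and Top attaches a motive of rank three over $\Q$, in general not selfdual, to each $a\in\Q^\times$. Ito, Koshikawa and Mieda proved its automorphy for $a=2$. We prove that it is automorphic over $\Q$ for every $a$, with local-global compatibility at all primes, including $p=\ell$. The proof rests on a $2$-adic automorphy lifting theorem for residually reducible representations over CM fields.
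\end{abstract}
\maketitle

\section{Introduction}

We show that every member of the family of motives in \cite{vGT} comes from an automorphic representation of $\GL_3(\A_\Q)$, and that the local parameters agree at every prime.

\subsection{The motives of van Geemen--Top}

For $a\in\Q^\times$, let $S_a$ be the minimal smooth projective model of
\[ t^2=xy(x^2-1)(y^2-1)(x^2-y^2+axy), \]
and let $\phi(x,y,t)=(y,-x,t)$. The function $s=y/x$ makes $S_a$ an elliptic surface. Let $T_{a,\ell}\subset H^2((S_a)_{\overline\Q},\Q_\ell)$ be the orthogonal complement of the section $x=1$ and the components of the fibres. It has dimension six, and $(\phi^*)^2=-1$ on it. Fix isomorphisms $\iota_\ell\colon\overline\Q_\ell\cong\mathbb C$. The $\iota_\ell^{-1}(\sqrt{-1})$-eigenspace of $\phi^*$ gives a representation
\[ \rho_{a,\ell}\colon \mathrm{Gal}(\overline\Q/\Q)\to\GL_3(\overline\Q_\ell). \]

These representations were expected to be automorphic. Numerical evidence for a few values of $a$ was given in \cite{vGT,vGKTV}. Ito--Koshikawa--Mieda \cite{IKM} settled the case $a=2$ by comparing $\rho_{2,2}$ with an eigenclass of level $128$ found by computer. Miagkov \cite{Mi} considered integral $a$ and proved potential automorphy, that is, automorphy over an unspecified number field.

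\subsection{The main results of this paper}

\begin{thm}\label{Main}
Let $a\in\Q^\times$.
\begin{enumerate}
\item There is a regular algebraic isobaric automorphic representation $\pi_a$ of $\GL_3(\A_\Q)$ such that, for all primes $\ell$ and $p$, equal or not,
\[ \mathrm{WD}(\rho_{a,\ell}|_{\mathrm{Gal}(\overline\Q_p/\Q_p)})^{\text{F-ss}}\cong\iota_\ell^{-1}\mathrm{rec}_{\Q_p}(\pi_{a,p}). \]
\item For all but finitely many $a$, and for every $a\equiv\pm2\pmod 5$, the representation $\pi_a$ is cuspidal and is not a twist of its dual.
\end{enumerate}
\end{thm}

\begin{cor}
Every $\pi_{a,p}$ is essentially tempered. If $\pi_a$ is cuspidal, then the $L$-function of $T_{a,\ell}$ and all its Dirichlet twists are entire and satisfy the expected functional equation.
\end{cor}

We deduce Theorem \ref{Main} from a statement about a single $2$-adic representation.

\begin{thm}\label{General}
Let $d\in\{2,3\}$, and let $V\colon\mathrm{Gal}(\overline\Q/\Q)\to\GL_d(\overline\Q_2)$ be continuous and unramified almost everywhere. Assume the following.
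\begin{enumerate}
\item $V$ is de Rham, with Hodge--Tate weights $0,1,2$ if $d=3$ and $0,2$ if $d=2$.
\item The image of $V$ is a pro-$2$ group whose Zariski closure contains $\SL_d$.
\item $V$ is pure of weight $2$ at every prime, and its monodromy operator has rank one at some prime.
\end{enumerate}
Then $V$ is automorphic.
\end{thm}

\begin{rem}
We do not know whether a non-cuspidal $\pi_a$ exists. Our proof uses the preprints \cite{AHTW1,AHTW2,He}, through Theorem \ref{LGC} below.
\end{rem}

\subsection{Outline of the proof}

The reduction of $\rho_{a,2}$ is unipotent. Residually reducible lifting theorems in rank two go back to Skinner--Wiles \cite{SW}; see \cite{Pa,DT} for later work. We need one in higher rank, without selfduality (Theorem \ref{Lifting}).

Given two congruent representations, we first join them by an approximate family over a solvable extension. We then correct the family by allowing ramification at Taylor--Wiles places. This step follows the relative deformation method of Fakhruddin--Khare--Patrikis \cite{FKP}. The new ramification is $2$-adically very small. This lets us choose lattices in the principal series at those places for which homology has bounded size. The argument of Calegari--Geraghty \cite{CG} then shows that the whole family lies in the support of a patched complex. Our analysis at the automorphic point follows Newton--Thorne \cite{NT} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW2}, who build on Pan \cite{Pa}.

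We also need local families at $2$. We construct them after tensoring with a sum of two characters (Proposition \ref{Local}). The proof moves Breuil--Kisin modules, in the spirit of Kisin's connectedness arguments, and uses Colmez's theorem that $\overline\Q_p$ is dense in $B_{\mathrm{dR}}^+$. For related results at larger primes, see \cite{BLL}.

Finally, Harris's tensor product trick \cite{Ha} lets us compare $V$ with a representation built from modular forms. Tensor products were used to match monodromy operators by Matsumoto \cite{Ma}.

\subsection{Outline of this paper}

Section 2 treats local families, and Section 3 the representations $\rho_{a,\ell}$. The lifting theorem is proved in Section 4. Theorems \ref{General} and \ref{Main} are proved in Section 5.

\section{Families of local Galois representations}

We write $G_K$ for the absolute Galois group of $K$. The $2$-adic cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. The coefficient field $E/\Q_2$ is finite and is enlarged when convenient. It has integers $\cO$, uniformizer $\varpi$ and residue field $\F$.

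A local representation is \emph{pure} if its Weil--Deligne representation is pure in the sense of \cite{TY}. Its \emph{monodromy type} is the Jordan type of $N$. Over a totally real or CM field, \emph{automorphic} means attached by \cite{HLTT,Sc} to a regular algebraic cuspidal representation. This property is preserved by solvable base change and descent between such fields, provided the restriction is irreducible \cite[Proposition 6.5.13]{ACC}.

\subsection{Linked representations}

We shall often use the following fact.

\smallskip\noindent$(*)$ Let $\mathcal X$ be a reduced irreducible rigid space which is an affinoid, an affine variety, or the generic fibre of a complete local domain. Any two smooth points of a Zariski open subset $\mathcal U$ lie in a smooth connected affinoid contained in $\mathcal U$.\smallskip

Indeed, choose a function $f$ which is non-zero at both points, such that $\{f\ne0\}$ is smooth and contained in $\mathcal U$. This locus is connected \cite{Con} and is an increasing union of affinoids.

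Let $K/\Q_p$ be finite. We call $r_1,r_2\colon G_K\to\GL_n(E)$ \emph{linked} if there are a finite extension $K'/K$, a smooth connected affinoid $\Sp A$, and a continuous $r\colon G_{K'}\to\GL_n(A)$ which specializes to $r_1|_{G_{K'}}$ and $r_2|_{G_{K'}}$ at two $E$-points. If $p=2$, we require all specializations of $r$ to be semistable with the same labelled Hodge--Tate weights.

\begin{lem}\label{Link}
\begin{enumerate}
\item Being linked is an equivalence relation on pure representations.
\item A pure representation is linked to its conjugates, and to the result of twisting its direct summands by potentially unramified characters.
\item If $p\neq2$, pure representations of the same monodromy type are linked.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For large $K'$ we have $r\equiv1$ modulo $\varpi A^\circ$. So linked representations lie on a common irreducible component of the lifting ring of the trivial representation of $G_{K'}$. For $p=2$ we use its semistable quotient \cite{Ki2}. Pure points of these rings are smooth, by \cite[Lemma 1.3.2]{BLGGT} and \cite[Theorem 1.2.7]{Al}. They therefore lie on a unique component, and two pure points of one component are linked by $(*)$.

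(2) For conjugates, apply $(*)$ to $\GL_n$. On an open subgroup, a potentially unramified character is unramified with Frobenius value $c\equiv1\pmod\varpi$. Use the family $1+y(c-1)$, $|y|\le1$.

(3) After conjugation and restriction, the representations are given by the same $N$ and by Frobenius matrices $\beta_1,\beta_2\equiv1\pmod\varpi$. The relation between Frobenius and $N$ is linear in Frobenius. So we may use $(1-y)\beta_1+y\beta_2$.
\end{proof}

\subsection{The case $p=2$}

Let $K/\Q_2$ be finite, with maximal unramified subfield $K_0$. Let $\chi$ be a crystalline character of $G_K$, pure of weight $0$, with all Hodge--Tate weights in $\{\pm1\}$. Assume that $\chi$ is \emph{balanced}: its weights sum to zero above each embedding of $K_0$. This condition persists when $K$ is enlarged.

\begin{prop}\label{Local}
Let $r_1,r_2$ be de Rham representations of $G_K$ of dimension $n\ge3$. Assume they are pure of the same weight, and have the same labelled Hodge--Tate weights and the same monodromy type. Then $r_1\otimes(\chi^h\oplus\chi^{-h})$ and $r_2\otimes(\chi^h\oplus\chi^{-h})$ are linked for all large $h$.
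\end{prop}

\begin{proof}
We may assume the $r_i$ are semistable. Identify their Weil--Deligne spaces so that the operators $N$ agree. The Frobenius operators then differ by an element of the centralizer of $N$ in $\GL_n$. That group is connected, so it equals $\mathbb G_m\cdot Z^\circ$, where $Z^\circ$ is the connected centralizer in $\SL_n$. After twisting $r_2$ by an unramified character of weight $0$, the difference lies in $Z^\circ$. In particular $\det r_1=\det r_2$. Enlarge $K$ and $E$ so that $r_1,r_2,\chi$ are trivial modulo $\varpi$ and $E$ contains the conjugates of $K$.

Let $P(u)$ be the Eisenstein polynomial of a uniformizer $\varpi_K$. Put $\mathfrak S=(\cO_{K_0}\otimes\cO)[[u]]$ and $R=\mathfrak S[1/P]$. For a reduced affinoid $A$ put $R_A=(\mathfrak S\hot_\cO A^\circ)[1/P]$. Completed tensor products in this proof are $2$-adic. A \emph{family} over $A$ is an invertible matrix $\Phi$ over $R_A$ together with a matrix $N$ over $K_0\otimes A$, such that
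\begin{itemize}
\item $\Phi\equiv T\varphi(T)^{-1}\pmod\varpi$ for some invertible matrix $T$ over $R_A/\varpi$;
\item $(\Phi|_{u=0},N)$ defines a $(\varphi,N)$-module.
\end{itemize}
The \emph{type} at a point of $\Sp A$ is the collection of elementary divisors of $\Phi$ at $u=\tau(\varpi_K)$, for $\tau\colon K\to E$.

The Breuil--Kisin module \cite{Ki1} of $r_i$ gives a family $(\Phi_i,N_i)$ over a point. Its type $\mu$ is given by the Hodge--Tate weights. We choose bases with $\det\Phi_1=\det\Phi_2$.

\smallskip\emph{Step 1: a family of constant determinant joining $(\Phi_1,N_1)$ and $(\Phi_2,N_2)$.}
The ring $R$ is a product of principal ideal domains. The group $G_0(\mathfrak S/P)$ is generated by the boundaries of the linear factors of $P$, so the localization sequence gives $SK_1(R)=0$. The ring $R/\varpi$ is a product of fields, and $R^\times\to(R/\varpi)^\times$ is onto. Hence $K_2(R)\to K_2(R/\varpi)$ is onto, and $SK_1(R,\varpi)=0$. By stability \cite{BMS}, the kernel of $\SL_n(R)\to\SL_n(R/\varpi)$ is generated by conjugates of elementary matrices $e_{kl}(\varpi c)$.

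Write $\Phi_i\equiv T_i\varphi(T_i)^{-1}$. After multiplying $T_2$ by a matrix in $\GL_n(\F)$, we have $T_2=\gamma T_1$ with $\gamma\in\SL_n(R/\varpi)$. Write $\gamma$ as a product of elementary matrices. Lift these factors, and their images under $\varphi$, to get $\gamma',\gamma''\in\SL_n(R)$. Then $\Phi_2=\gamma'\Phi_1\gamma''^{-1}\kappa$, where $\kappa$ is a product of conjugates of matrices $e_{kl}(\varpi c)$. Multiply the off-diagonal entry of each of these elementary factors by a variable $y$. We obtain $\Theta\in\GL_n(R[y])$, which joins $\Phi_1$ to $\Phi_2$, has constant determinant, and satisfies the first condition on a family.

Put $\mathcal N=Z^\circ\times(\mathrm{Res}_{K_0/\Q_2}\SL_n)_E$. Modifying Frobenius by the first factor and changing basis by the second gives $(\varphi,N)$-modules $(\beta,N)$ over $\mathcal N$ with $\det\beta$ constant. Both $(\Phi_i|_{u=0},N_i)$ occur among them. So the matrix $(\Theta|_{u=0})^{-1}\beta$ on $\A^1\times\mathcal N$ has determinant one, and is the identity at two marked points. Where its leading principal minors are invertible, it is a product $\prod(1+c_kY_k)$. Here $Y_k\in M_n(\Z)$, $Y_k^2=0$, and $c_k$ vanishes at the marked points. This follows from Gauss elimination and the identity
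\[ \mathrm{diag}(c,c^{-1})=e_{12}(c-1)\cdot e_{21}(1)e_{12}(c^{-1}-1)e_{21}(-1)\cdot e_{21}(1-c). \]
By $(*)$, this locus contains a smooth connected affinoid $\Sp A$ which contains both marked points and on which $|y|\le1$. For large $b$, the matrix
\[ \Psi=\Theta\prod_k\bigl(1+c_k(P(0)/P(u))^bY_k\bigr) \]
lies in $\GL_n(R_A)$, is congruent to $\Theta$ modulo $\varpi$, and equals $\beta$ at $u=0$. It gives the required family.

\smallskip\emph{Step 2: families of constant type.}
Let $w\in R^\times$ be the Frobenius of the Breuil--Kisin module of $\chi$. Since $\chi$ is balanced and residually trivial, we can choose the basis so that $w\equiv1\pmod\varpi$. Choose $g_z\in\SL_2(\Z[z])$ with $g_0=1$ and $g_1$ antidiagonal, and put
\[ Y_z=\mathrm{diag}(w^h,1)\,g_z\,\mathrm{diag}(w^{-h},1)\,g_z^{-1}\qquad(|z|\le1). \]
Then $Y_z\equiv1\pmod\varpi$, $Y_0=1$ and $Y_1=\mathrm{diag}(w^h,w^{-h})$. Consider the three families
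\[ \Phi_1\otimes Y_z,\qquad\Psi\otimes1_2,\qquad\Phi_2\otimes Y_z, \]
with monodromy $N\otimes1$. Put $\nu=(\mu+h,\mu-h)$. The first and third have type $\le\nu$ in the dominance order. So does the second for large $h$, because $\Psi$ has bounded poles and constant determinant.

Let $\Phi$, over $\Sp A$, be one of these families. Consider matrices $\Gamma$ of determinant one whose entries are rational functions on $\mathbb P^1_u$, with poles only at the roots of $P$, and with $\Gamma|_{u=0}=1$. Such matrices parametrize an open subset of the product of the affine Grassmannians at these roots, namely the locus where the modified bundle on $\mathbb P^1$ is trivial. Hence the reduced space
\[ \mathcal W=\{(x,\Gamma):\Phi(x)\Gamma\text{ has type}\le\nu\} \]
is Zariski open in the product of $\Sp A$ with Schubert varieties. It is therefore normal, and its locus of type $\nu$ is smooth, open and dense.

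On $\mathcal W$, the entries of $P^b(\Gamma-1)$ are polynomials of bounded degree, for a fixed $b$. Requiring their coefficients to be divisible by $\varpi$ defines an affinoid. Its connected component $\mathcal W'$ containing $\Gamma=1$ is irreducible, and $\Phi\Gamma$ is a family over $\mathcal W'$.

For $i=1,2$, choose $\Gamma_i$ such that $(\Phi_i\otimes1)\Gamma_i$ has type $\nu$. Take it so close to $1$ that this member occurs in both adjacent spaces $\mathcal W'$. By $(*)$, consecutive members of
\begin{equation}\label{four}
\Phi_1\otimes Y_1,\quad(\Phi_1\otimes1)\Gamma_1,\quad(\Phi_2\otimes1)\Gamma_2,\quad\Phi_2\otimes Y_1
\end{equation}
lie in a family of constant type $\nu$ over a smooth connected affinoid.

\smallskip\emph{Step 3: periods.}
Let $(\Phi,N)$, over $A$, be one of these three families. Let $D$ be its $(\varphi,N)$-module and $\beta=\Phi|_{u=0}$. Send $u$ to $[\varpi_K^\flat]$. From now on the period rings $B_{\mathrm{cris}},B_{\mathrm{st}},B_{\mathrm{dR}}$ have coefficients in $A$. Since $A^\circ$ has an orthonormal basis, this extension of coefficients preserves exact sequences of Banach spaces.

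The map $\varphi-1$ is onto on $\mathbb C_2^\flat\otimes A^\circ/\varpi$. So $T$ lifts to an invertible matrix over $W(\mathbb C_2^\flat)\hot A^\circ$ with $\Phi\varphi(T)=T$. Let $\mathfrak t\in A_{\inf}$ be the usual element with $\varphi(\mathfrak t)/\mathfrak t\in P\cdot\cO_{K_0}^\times$. It is a unit in $B_{\mathrm{dR}}^+$, and $\varphi(\mathfrak t)$ is a unit in $B_{\mathrm{cris}}$.

If $\varphi(v)=Mv+v'$, with $M$ and $v'$ over $A_{\inf}\hot A^\circ$, then $v$ has entries in that ring. Modulo $\varpi$ this follows from $|v|^2\le\max(|v|,1)$, and one continues by successive approximation. Hence $\mathfrak t^bT^{\pm1}$ have entries in $A_{\inf}\hot A^\circ$ for large $b$.

The limit
\[ Z=\lim_k\varphi(\Phi)\cdots\varphi^k(\Phi)\bigl(\varphi(\beta)\cdots\varphi^k(\beta)\bigr)^{-1} \]
exists in $\GL_{2n}(B^+_{\mathrm{cris}})$. Indeed, the factors and their inverses are bounded, because $\varphi(P)/2$ is a unit of $A_{\mathrm{cris}}$. Moreover $\varphi^k(\Phi-\beta)$ is a bounded multiple of $u^{2^k}$, which decays faster than any geometric sequence. Put
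\[ X=\exp(\pm N\log u)\,\beta Z^{-1}\varphi(T)\in\GL_{2n}(B_{\mathrm{st}}), \]
with the sign for which the total monodromy kills $X$. Its columns lie in $(D\otimes B_{\mathrm{st}})^{\varphi=1,N=0}$.

Let $L$ be the $B_{\mathrm{dR}}^+$-span of these columns, and put $\delta=u-\varpi_K$. We have $\varphi(T)=\Phi^{-1}T$ with $T\in\GL_{2n}(B^+_{\mathrm{dR}})$. So $L$ is defined over $(K\otimes A)[[\delta]]$ and has relative position $-\nu$. At the two ends of \eqref{four}, the construction in \cite[\S1.2]{Ki1} shows that $L=\mathrm{Fil}^0(D\otimes B_{\mathrm{dR}})$ for the Hodge filtration of $r_i\otimes(\chi^h\oplus\chi^{-h})$.

Choose $g\in\GL_{2n}(K\otimes E)$ such that the lattices of all four members of \eqref{four} lie in the $g$-translate of the big cell of the Schubert cell. After shrinking $A$ by $(*)$, the lattice $L$ is spanned by the columns of $g\,U(\delta)\delta^{-\nu}$. Here $U$ is the unique unipotent polynomial matrix in the normal form for that cell. At the two ends, $U$ is constant.

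\smallskip\emph{Step 4: Galois representations.}
Choose $b$ such that $L_1=t^{-b}D\otimes B_{\mathrm{dR}}^+$ satisfies $t^{2b}L_1\subset L\subset L_1$. By \cite{Co}, there are elements $\delta'\in\overline K$ arbitrarily close to $\delta$ modulo $t^{2b}$. We use the same $\delta'$ for all three families, and put $K'=K(\delta')$. Let $L'$ be spanned by the columns of $g\,U(\delta')\delta^{-\nu}$. This lattice comes from a filtration of type $\nu$ on $D_{K'}$, so it is $G_{K'}$-stable. We have $L'=\eta L$ with $\eta\in\GL_{2n}(B_{\mathrm{dR}}^+)$ close to $1$ modulo $t^{2b}$.

Put $\mathcal V=(D\otimes B_{\mathrm{st}})^{\varphi=1,N=0}\cap L_1$. This is a closed submodule of the Banach module $X\cdot(B_{\mathrm{cris}}^{\varphi=1}\cap t^{-2b}B_{\mathrm{dR}}^+)^{2n}$. The fundamental exact sequence gives
\[ 0\to XA^{2n}\to\mathcal V\to L_1/L\to0. \]
The Hahn--Banach theorem, applied before extending coefficients, gives a continuous $A$-linear retraction $\mathrm{pr}\colon\mathcal V\to XA^{2n}$. The map $v\mapsto(\mathrm{pr}\,v,\ \eta^{-1}v\bmod L)$ is an isomorphism for $\eta=1$, hence also for our $\eta$. So $\mathcal V\cap L'$ is free over $A$, with a basis $X'$ close to $X$.

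The determinant of $X^{-1}X'$ lies in $B_{\mathrm{cris}}^{\varphi=1}\cap B^+_{\mathrm{dR}}=A$ and is close to $1$. Thus $X'$ is a basis of $D\otimes B_{\mathrm{st}}$ and of $L'$. It follows that $\mathcal V\cap L'$ is a continuous representation of $G_{K'}$ over $A$. Its specializations are semistable with weights $\nu$, and their $(\varphi,N)$-modules are the specializations of $D$.

At the ends of \eqref{four} we have $L'=L$, so we recover $r_i\otimes(\chi^h\oplus\chi^{-h})$. At each middle member, the two adjacent families give the same representation. It has the Weil--Deligne representation of $r_i\oplus r_i$, so it is pure. Lemma \ref{Link} completes the proof.
\end{proof}

\section{The three-dimensional representations of van Geemen--Top}

\subsection{The construction}

With $r=t/x^2$, the generic fibre of $s\colon S_a\to\mathbb P^1$ is
\[ r^2=s(1+as-s^2)(x^2-1)(s^2x^2-1). \]
The singular fibres have type $I_2^*$ at $0,\infty$, type $I_4$ at $\pm1$, and type $I_0^*$ at the roots of $1+as-s^2$. Let $j\colon U\to\mathbb P^1$ be the complement of these six points. Let $\mathcal F$ be the sheaf on $U$ given by $H^1$ of the fibres. Then $T_{a,\ell}=H^1(\mathbb P^1_{\overline\Q},j_*\mathcal F)$ has dimension $10-4=6$.

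The map $\phi$ permutes the $2$-torsion sections, and $\phi^2$ acts by $-1$ on $\mathcal F$. The cup product puts the two eigenspaces of $\phi^*$ in duality. The $\rho_{a,\ell}$ are the fibres of a lisse sheaf on $\mathrm{Spec}\,\Z[a,1/2\ell a(a^2+4)]$, because the six points stay distinct there. Interchanging $x$ and $y$ shows that $\rho_{-a,\ell}$ is a quadratic twist of $\rho_{a,\ell}^\vee(-2)$.

\subsection{Properties of $\rho_{a,\ell}$}

\begin{prop}\label{Prop}
\begin{enumerate}
\item $\rho_{a,\ell}$ is de Rham with Hodge--Tate weights $0,1,2$.
\item For all $\ell,p$, the representation $\iota_\ell\mathrm{WD}(\rho_{a,\ell}|_{G_{\Q_p}})^{\text{F-ss}}$ is pure of weight $2$ and independent of $\ell$.
\item The image of $\rho_{a,2}$ is a pro-$2$ group.
\item If $a\ne\pm2$, the monodromy operator of $\rho_{a,2}$ has rank one at some odd prime.
\end{enumerate}
\end{prop}

\begin{proof}
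(1) The Euler number of $S_a$ is $36$, so $p_g=2$. The forms $x\,dx\wedge dy/t$ and $y\,dx\wedge dy/t$ span $H^{2,0}$, and $\phi^*$ has eigenvalues $\pm\sqrt{-1}$ on their span. So each eigenspace has Hodge numbers $(1,1,1)$.

(2) Purity is the weight-monodromy theorem for surfaces; see \cite[\S\S5.3--5.4]{IKM}. The traces of $\sigma$ and $\sigma\phi^*$, for $\sigma\in W_{\Q_p}$, are independent of $\ell$ by \cite[Lemma 3.6]{IKM}, since $b_1(S_a)=0$. A pure Frobenius-semisimple representation is determined by its traces \cite[Lemma 1.4]{TY}.

(3) The $2$-torsion of the generic fibre is rational. So every constituent of the reduction of $T_{a,2}$ occurs in $H^1_c(U_{\overline\Q},\F_2)$. The Galois group acts on this space through $\mathrm{Gal}(\Q(\sqrt{a^2+4})/\Q)$.

(4) Write $a=b/c$ in lowest terms. Reducing modulo powers of $2$ shows that $b^2+4c^2$ is a power of $2$ only for $a=\pm2$. Let $p$ be an odd prime factor of it. The curve $C\colon r^2=s(1+as-s^2)$ acquires a node modulo $p$, at a point $s_0$ with $s_0^2=-1$.

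Let $\mathcal J$ be the sheaf given by $H^1$ of $r^2=(x^2-1)(s^2x^2-1)$. This family has four multiplicative fibres and no other singular fibre, so $H^1(\mathbb P^1_{\overline\Q},j_*\mathcal J)=0$. Hence $T_{a,2}=H^1(C_{\overline\Q},j_*\mathcal J)$, where we have pulled $\mathcal J$ back to $C$. This sheaf is lisse at the node, and tamely ramified along a divisor which is \'etale over $\Z_p$. It is geometrically irreducible on the special fibre, so $H^2$ vanishes there. The vanishing cycle sequence is therefore
\[ 0\to H^1(C_{\overline\F_p},j_*\mathcal J)\to T_{a,2}\to\mathcal J_{s_0}(-1)\to0, \]
up to an unramified quadratic twist of the last term. That term has dimension two and weight three. So $N$ has rank at most two on $T_{a,2}$, and it is non-zero by purity. By duality it has rank one on each eigenspace.
\end{proof}

\begin{cor}\label{Cases}
Let $a\neq\pm2$. Either $\rho_{a,2}$ satisfies the hypotheses of Theorem \ref{General}, or its semisimplification is $W\oplus\xi$, where $\xi\epsilon$ has finite order and $W$ satisfies those hypotheses with $d=2$.
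\end{cor}

\begin{proof}
For $d\le3$, an irreducible subgroup of $\GL_d$ whose Lie algebra contains a nilpotent of rank one contains $\SL_d$. This settles the irreducible case.

A one-dimensional constituent $\xi$ is de Rham of weight $2$. So $\xi\epsilon$ has finite order, and $\xi$ has Hodge--Tate weight $1$. Hence there is at most one such constituent, and the other constituent $W$ has weights $0,2$. At each prime, $W$ and $\rho_{a,2}$ have the same graded pieces in weights other than $2$, compatibly with $N$. So $W$ is pure, and has $N\ne0$ at the prime of Proposition \ref{Prop}(4).
\end{proof}

\section{A $2$-adic automorphy lifting theorem}

For a number field $F$, put $F_\infty=F(\mu_{2^\infty})$.

\begin{thm}\label{Lifting}
Let $F$ be an imaginary CM field. Let $\rho_1,\rho_2\colon G_F\to\GL_n(E)$ be continuous, unramified almost everywhere and de Rham. Assume the following.
\begin{enumerate}
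\item $\rho_1$ is automorphic.
\item The semisimplified reductions of $\rho_1,\rho_2$ are isomorphic, with image of odd order.
\item At every finite place, $\rho_1$ and $\rho_2$ are pure and linked.
\item Each $\rho_i|_{G_{F_\infty}}$ is absolutely irreducible, and $\rho_i(g)$ has $n$ distinct eigenvalues for $g$ in a dense subset of $G_{F_\infty}$.
\end{enumerate}
Then $\rho_2$ is automorphic.
\end{thm}

The proof occupies this section. Twist both representations by a power of $\epsilon$, so that the weights of $\rho_1$ and of its conjugate dual twisted by $\epsilon^{1-2n}$ differ by more than $2$. Let $\pi$ be the cuspidal representation attached to $\rho_1$.

\subsection{The results of Scholze, Hevesi and A'Campo--Hevesi--Thorne--Whitmore}\label{Setup}

Let $S$ be a finite set of finite places, stable under complex conjugation, which contains the $2$-adic places and the ramified places of $\pi$. Consider the following conditions.
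\begin{itemize}
\item Every $\pi_v$ has an Iwahori-fixed vector.
\item Each prime which lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$.
\item Each $2$-adic place of the maximal totally real subfield $F^+$ has degree less than $[F^+:\Q]/4$.
\item $S$ contains a place $v_0$ at which $\pi$ is unramified, whose residue characteristic is odd and unramified in $F$.
\end{itemize}
They can be arranged by a solvable CM extension which is disjoint from any given finite extension, as in \cite[\S6.5]{ACC}.

Let the level $K$ be the principal congruence subgroup at $v_0$, Iwahori at the other places of $S$, and maximal elsewhere. Let $\mathcal V$ be the integral local system of the weight of $\pi$ on the locally symmetric space $X_K$. Let $\mathfrak m$ be the maximal ideal of the Hecke algebra given by $\pi$. Fix a prime $\ell$ which splits in $F$ and is prime to $S$.

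A \emph{Taylor--Wiles set} $Q$ consists of places $w$ of degree one, prime to $S$ and $\ell$, at which Frobenius has $n$ distinct eigenvalues in $\cO$ under $\rho_1$. The level $K_1(Q)$ has at $w$ the kernel $\mathrm{Iw}_1$ of the map from the Iwahori subgroup $\mathrm{Iw}$ to the $2$-part of $(k(w)^\times)^n$. There are commuting characters $t_{w,1},\dots,t_{w,n}$ of $F_w^\times\cong W_{F_w}^{\mathrm{ab}}$ with values in the Hecke algebra of $\mathrm{Iw}_1$ \cite[\S2.2]{ACC}.

Let $R_Q$ be the universal deformation ring of the residual group determinant of $\rho_1$ on $G_{F,S\cup Q}$. Fix a large interval containing the Hodge--Tate weights of $\rho_1$. Let $I_Q^{\mathrm{st}}\subset R_Q$ cut out the determinants which are semistable with weights in this interval \cite[\S2.3]{NT}. Let $\mathbb T(Q,m)$ be the algebra generated by the unramified Hecke operators and the values of the $t_{w,l}$ on $H^*(X_{K_1(Q)},\mathcal V/\varpi^m)_{\mathfrak m}$.

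\begin{thm}[\cite{Sc,He,AHTW1}; see {\cite[\S4]{AHTW2}}]\label{LGC}
Fix $q$. There are an integer $e$, and a Hecke operator $\delta$ at $\ell$ with non-zero eigenvalue on $\pi$, with the following property. For every Taylor--Wiles set $Q$ of size $q$ and every $m$, there are an ideal $J$ with $J^e=0$ and a map $R_Q\to\mathbb T(Q,m)/J$ such that:
\begin{enumerate}
\item Frobenius polynomials outside $S\cup Q$ map to the Hecke polynomials;
\item for $w\in Q$, the characteristic polynomial of $\sigma\in W_{F_w}$ maps to $\prod_l(X-t_{w,l}(\sigma))$;
\item the image of $(\delta I_Q^{\mathrm{st}})^e$ is zero.
\end{enumerate}
\end{thm}

There is no condition on $\mathfrak m$. The twist made above ensures that $\delta$ does not vanish on $\pi$.

\subsection{Choice of constants}\label{Constants}

Enlarge $E$ and choose bases so that the $\rho_i$ are integral and $\rho_1\equiv\rho_2\pmod{\varpi^2}$. We also arrange that their reduction $\bar\rho$ has image of odd order, and that $E$ contains the eigenvalues of all $\rho_i(g)$. Let $S_0$ consist of the $2$-adic places and the ramified places of $\rho_1,\rho_2$.

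Let $\Sp A$ be the product of the affinoids given by (3), for $v\in S_0$, with the disc $|T|\le1$. It has two marked points $x_1,x_2$, at which $T=0,1$. It carries representations $r_v$ of open subgroups of the $G_{F_v}$. Shrink these subgroups so that $r_v\equiv1\pmod{\varpi^2A^\circ}$.

Let $\Lambda\subset A^\circ$ be topologically generated over $\cO$ by $\varpi T$ and by the entries of $(r_v(g)-1)/\varpi$, with $g$ running through finite sets of topological generators. It is a complete local Noetherian domain with residue field $\F$. Let $I$ be the kernel of $(x_1,x_2)\colon\Lambda\to\cO\times\cO$. Then $\Lambda/I=\cO\times_\F\cO$ and $I\cap\varpi^b\Lambda=\varpi^bI$ for all $b$.

Let $H\subset\GL_n(\Lambda)\times\Z_2^\times$ be topologically generated by the following finitely many elements:
\begin{itemize}
\item $((1-T)\rho_1(g)+T\rho_2(g),\epsilon(g))$, for elements $g$ generating the image $H_0$ of $(\rho_1,\rho_2,\epsilon)$;
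\item $(1+\varpi xE_{kl},1)$, for generators $x$ of $I$ and all matrix units $E_{kl}$.
\end{itemize}
Then $H$ maps onto $H_0$, and is an extension of the image of $\bar\rho$ by a pro-$2$ group. A finitely generated subgroup of $1+\varpi M_n(\Lambda)$ is finite modulo each $\varpi^b$. So $H$ and the $r_v$ have finite image in $\GL_n(\Lambda/\varpi^b)$.

Put $H^1=\ker(H\to\Z_2^\times)$. By (4) and the choice of generators, the $\Lambda$-span of $H^1$ contains $\varpi^{c_0}M_n(\Lambda)$ for some $c_0$. Let $c_1$ be the valuation of some non-zero $\epsilon(\gamma)-1$, with $\gamma\in G_F$. Put
\[ c=4c_0+c_1,\qquad k=c+1. \]

\begin{lem}\label{Trace}
Let $F'/F$ be finite with $\epsilon(G_{F'})=\epsilon(G_F)$. Let $\rho\colon G_{F'}\to\GL_n(\Lambda/\varpi^k)$ be such that the span $\mathcal R$ of $\rho(G_{F'_\infty})$ contains $\varpi^{c_0}M_n$. Let $\mathcal M$ be a discrete $\Lambda/\varpi^k$-module, and $z$ a cocycle of $G_{F'}$ in $M_n(\mathcal M)(1)$. If $\Tr(z(g)\rho(g))=0$ for all $g\in G_{F'_\infty}$, then $\varpi^c[z]=0$.
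\end{lem}

\begin{proof}
The map $\partial(g)=z(g)\rho(g)$ extends to a derivation of the group algebra of $G_{F'_\infty}$, with values of trace zero. If $\rho(x)=0$, then $\Tr(\partial(x)\rho(y))=\Tr\,\partial(xy)=0$ for all $y$, so $\varpi^{c_0}\partial(x)=0$. Thus $\partial'=\varpi^{c_0}\partial$ is a derivation of $\mathcal R$. For $Y=\sum_l\partial'(\varpi^{c_0}E_{l1})\varpi^{c_0}E_{1l}$, we have $\varpi^{2c_0}\partial'(x)=Yx-xY$.

So $\varpi^{3c_0}[z]$ is inflated from $\mathrm{Gal}(F'_\infty/F')$. Multiplication by $\varpi^{c_0}$ sends $G_{F'_\infty}$-invariant matrices to scalars. Finally, $\epsilon(\gamma)-1$ kills $H^1(\mathrm{Gal}(F'_\infty/F'),\mathcal M(1))$.
\end{proof}

Let $H(k)$ be the kernel of $H\to\GL_n(\Lambda/\varpi^k)\times(\Z/2^k)^\times$. Let $H'$ be the closed subgroup generated by its commutators and $2^k$-th powers. This is open in $H$. By (4), there is a finite set $\mathcal T$ of representatives of $H^1/(H^1\cap H')$ whose members have distinct eigenvalues at both $x_1$ and $x_2$.

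By $(*)$, we can shrink $\Sp A$ so that the discriminants $d_h$ of all $h\in\mathcal T$ are units. Pass to a connected finite \'etale cover on which all their eigenvalues are defined, and lift $x_1,x_2$ to it. Choose $c'$ such that every $\varpi^{c'}/d_h$ is topologically nilpotent there. Adjoining these elements and the eigenvalues to $\Lambda$ gives a complete local Noetherian domain $\Lambda'$ with residue field $\F$, again with points $x_1,x_2$. Fix
\[ j\ge\max(k,2c'+1). \]
None of these choices changes when we extend $F$ below.

\subsection{An approximate family}

By \cite[Lemma 4.1.2]{CHT}, we may replace $F$ by a solvable CM extension whose completions at finitely many places are as large as we like. We may keep it disjoint from a given finite extension. In particular, we can preserve the image of a homomorphism onto a finitely generated, virtually pro-$2$ group, since the Frattini subgroup of such a group is open. All extensions below are of this kind.

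Let $\overline H$ be the image of $H$ in $\GL_n(\Lambda/\varpi^{j+c}I)\times\Z_2^\times$.

\begin{lem}
After such extensions, $G_F\to H_0$ lifts to a surjection $(\rho,\epsilon)\colon G_F\to\overline H$.
\end{lem}

\begin{proof}
The kernel of $\overline H\to H_0$ is a finite $2$-group. We lift through one chief factor $\mathcal A$ at a time. The group $G_F$ acts on $\mathcal A$ through the extension $F_{\bar\rho}/F$ cut out by $\bar\rho$, which has odd degree. So the obstruction group $H^2(G_F,\mathcal A)$ injects into a sum of copies of the $2$-torsion of the Brauer group of $F_{\bar\rho}$. The obstruction therefore dies in an extension of even local degree at finitely many places.

Choose a place which splits in $F_{\bar\rho}$ and at which the resulting lift is unramified. By corestriction from $F_{\bar\rho}$, there is a class in $H^1(G_F,\mathcal A)$ ramified there. Twist the lift by it. The image now meets $\mathcal A$ non-trivially, so it contains $\mathcal A$.
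\end{proof}

For a place $v$ above $S_0$, we continue to write $r_v$ for the restricted local family. We conjugate it by an element of $H$ so that it reduces to $(\rho_1,\rho_2)$ modulo $I$. Extend $F$ so that each $r_v$ is defined on all of $G_{F_v}$, and so that $r_v$ and $\rho|_{G_{F_v}}$ are both trivial modulo $\varpi^{j+c}$. Then
\[ \rho|_{G_{F_v}}=r_v\bmod\varpi^{j+c}I. \]
We also arrange that $\rho$ is unramified at all other places, and that the conditions of Section \ref{Setup} hold for a set $S$ containing the places above $S_0$. At the remaining $v\in S$, let $r_v$ be any unramified lift of $\rho|_{G_{F_v}}$ to $\Lambda$. The field $F$ is now fixed.

\subsection{Correction at Taylor--Wiles places}

Let $F_1$ be cut out by $\rho\bmod\varpi^k$ and $\epsilon\bmod2^k$. Let $F_2$ be the maximal abelian extension of $F_1$ of exponent $2^k$ which is unramified outside $S$. Every cocycle of $G_{F,S}$ in a module $M_n(\mathcal M)(1)$ as in Lemma \ref{Trace} factors through the finite group $\mathrm{Gal}(F_2/F)$.

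The groups $G_{F_2}$ and $H'$ have the same image in $\overline H$. So we can choose $g_1,\dots,g_q\in G_{F_\infty}$ which represent its whole image in $\mathrm{Gal}(F_2/F)$, and such that $\rho(g_i)$ is the image of some $h_i\in\mathcal T$. For any such cocycle $z$, Lemma \ref{Trace} gives
\begin{equation}\label{kill}
\Tr(z(g_i)\rho(g_i))=0\ \text{ for all }i\quad\Longrightarrow\quad\varpi^c[z]=0.
\end{equation}

For each large $m$, use the Chebotarev density theorem to choose a Taylor--Wiles set $Q_m=\{w_1,\dots,w_q\}$. We take its residue characteristics distinct and congruent to $1$ modulo $2^{2m}$. We require that Frobenius lifts $\Fr_i$ at $w_i$ tend to $g_i$ in $G_{F,S}$ as $m\to\infty$. Let $\tau_i$ generate tame inertia at $w_i$.

\begin{prop}\label{Family}
For large $m$ there is $\rho^{(m)}\colon G_{F,S\cup Q_m}\to\GL_n(\Lambda/\varpi^mI)$, congruent to $\rho$ modulo $\varpi^jI$, such that:
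\begin{enumerate}
\item[(a)] its restriction at each $v\in S$ is conjugate to $r_v$;
\item[(b)] $\rho^{(m)}(\tau_i)=1+s_i\rho^{(m)}(\Fr_i)$ for some $s_i\in\varpi^jI$.
\end{enumerate}
\end{prop}

\begin{proof}
The representation $\rho$ is a solution modulo $\varpi^{j+c}I$. Suppose we have a solution modulo $\varpi^bI$, where $j+c\le b<m$. Its local restrictions have lifts modulo $\varpi^{b+k}I$ which satisfy (a) and (b). At $w_i$ we simply lift $s_i$ and the image of $\Fr_i$; the tame relation holds by the congruence on the residue characteristic.

The kernel of $\Lambda/\varpi^{b+k}I\to\Lambda/\varpi^bI$ has square zero and is isomorphic to $\mathfrak n=I/\varpi^kI$. Define local conditions on $M_n(\mathfrak n)$ as follows. Put $\mathcal L_v=0$ for $v\in S$. Let $\mathcal L_{w_i}$ consist of the classes whose value on $\tau_i$ lies in $\mathfrak n\cdot\rho(\Fr_i)$. Twisting the local lifts by such classes preserves (a) and (b), because $s_i\mathfrak n=0$.

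The obstruction $o$ to a global lift which differs from our local lifts by classes in $\mathcal L$ lies in $H^2_{\mathcal L}(M_n(\mathfrak n))$. By Poitou--Tate duality, this group is dual to the dual Selmer group; see \cite[\S\S2.2--2.3]{CHT}. The dual Selmer group consists of the classes $z\in H^1(G_{F,S},M_n(\mathfrak n^\vee)(1))$ with $\Tr(z(\Fr_i)\rho(\Fr_i))=0$ for all $i$. By \eqref{kill}, $\varpi^co=0$.

Now consider $\Lambda/\varpi^{b+1}I\to\Lambda/\varpi^{b-c}I$. Its kernel also has square zero and is isomorphic to $\mathfrak n$. The natural map from the first extension to this one is multiplication by $\varpi^c$ on $\mathfrak n$. So the obstruction here is $\varpi^co=0$. We obtain a solution modulo $\varpi^{b+1}I$ which agrees with the old one modulo $\varpi^{b-c}I$.
\end{proof}

\subsection{Lattices in principal series}

Fix $w=w_i\in Q_m$. Write $G=\GL_n(F_w)$ and $G_0=\GL_n(\cO_{F_w})$. We work over $\cO'=\cO/\varpi^{m+c'}$, in which $\#k(w)=1$. Put
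\[ \mathcal B_i=\cO'[\alpha_{i,1}^{\pm1},\dots,\alpha_{i,n}^{\pm1},y_{i,1},\dots,y_{i,n},u_i]/(u_id_i-\varpi^{c'}), \]
where $d_i$ is the discriminant of $\prod_l(X-\alpha_{i,l})$. Let $\chi_{i,l}$ be the tame character of $W_{F_w}$ with
\[ \chi_{i,l}(\Fr_i)=\alpha_{i,l},\qquad\chi_{i,l}(\tau_i)=1+\varpi^jy_{i,l}. \]

Let $\Pi_i$ be the base change of $\cO'[G/\mathrm{Iw}_1]$ to $\mathcal B_i$ along $t_{w,l}\mapsto\chi_{i,l}$. Let $P_i$ be the base change of $\cO'[G/G_0]$ to $\mathcal B_i$. Here the spherical Hecke algebra is identified with the symmetric Laurent polynomials in the $\alpha_{i,l}$. We write $M\approx M'$ if there are maps in both directions whose composites are multiplication by $\varpi^{c'}$.

\begin{lem}\label{Lattice}
The modules $P_i$ and $\Pi_i$ are free over $\cO'$, and the base changes defining them have no higher Tor. The same holds with $\mathcal B_i/(y)$ in place of $\mathcal B_i$, and $\Pi_i/(y)\approx P_i/(y)$. Moreover, there is a $\mathcal B_i[G]$-module $L_i$, free over $\cO/\varpi^m$, with
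\[ L_i/\varpi\cong P_i/\varpi,\qquad L_i\approx\Pi_i/\varpi^m. \]
\end{lem}

\begin{proof}
We omit the index $i$. The Iwahori--Hecke algebra is $\cO'[\Z^n\rtimes\mathfrak S_n]$. We first show that $d$ is injective on $\F[G/\mathrm{Iw}]$. Suppose $f\alpha_l=f\alpha_{l'}$ with $l\neq l'$. Then $f\alpha^{b\lambda}=f\alpha^{b\lambda'}$ for two distinct dominant weights $\lambda,\lambda'$ and all $b\geq0$. For large $b$ the two sides have disjoint supports. Since $\alpha^{b\lambda}$ is invertible, $f=0$.

It follows that $d$ is also injective on $\F[G/G_0]$. The module $\cO'[G/\mathrm{Iw}_1]$ is free over $\cO'[\mathrm{Iw}/\mathrm{Iw}_1]$, and $\cO'[\Z^n]$ is free over its symmetric subring. The only remaining operation in either base change is the quotient by $ud-\varpi^{c'}$, which is injective modulo $\varpi$. This proves the assertions on freeness and Tor.

Let $P'=\cO'[G/\mathrm{Iw}]\otimes_{\cO'[\Z^n]}\mathcal B$. Then $P'/(y)=\Pi/(y)$ and $P'/\varpi^j=\Pi/\varpi^j$. We compare $P$ and $P'$ as in \cite[\S3]{NT}. Let $\mathbf e$ be the sum of the elements of $\mathfrak S_n$, so that $\cO'[G/G_0]=\cO'[G/\mathrm{Iw}]\mathbf e$. Let $(\theta_b)$ be a basis of $\Z[\Z^n]$ over its symmetric subring. Write the dual basis for the trace form as $(\theta'_b/d)$; the $\theta_b'$ lie in $\Z[\Z^n]$. The natural map $f\colon P\to P'$ and the map $v\mapsto\sum_bv\theta_b\mathbf e\otimes\theta_b'$ have both composites equal to $d$. Multiplying the second map by $u$ gives $P\approx P'$.

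Let $\widetilde L\subset\Pi$ be the preimage of the image of $f(P)$ in $P'/\varpi^j=\Pi/\varpi^j$. Put $L=\widetilde L/\varpi^m\widetilde L$. We have $\varpi^{c'}\Pi\subset\widetilde L\subset\Pi$. So $\widetilde L$ is a direct sum of cyclic $\cO$-modules of length at least $m$. Hence $L$ is free over $\cO/\varpi^m$, and $L\approx\Pi/\varpi^m$. Since $j>c'$, we have $\widetilde L/\varpi=f(P)/\varpi$. This equals $P/\varpi$, because $\ker f\subset\varpi^mP$.
\end{proof}

\subsection{Patching}

By \cite[Lemma 2.13]{NT}, there are surjections $\cO[[z_1,\dots,z_g]]\to R_{Q_m}$ with $g$ independent of $m$. By Chebotarev, we may take the image of each $z_s$ to correspond to an unramified Hecke operator. We let $z_s$ act through that operator, and we take $z_1=\varpi\delta$.

Let $\bar\alpha_{i,l}\in\F$ be the reductions of the eigenvalues of $h_i$ in $\Lambda'$. Let $B$ be the completion of
\[ \cO[\alpha_{i,l}^{\pm1},y_{i,l},u_i,z_s]/(u_id_i-\varpi^{c'})_{1\le i\le q} \]
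at the $\F$-point $\alpha=\bar\alpha$, $y=u=z=0$. Let $\mathfrak J_m\subset B$ be generated by $\varpi^m$, by the preimage of $I^{\mathrm{st}}_{Q_m}$, and by the relations which say that each $\sigma\in W_{F_{w_i}}$ has characteristic polynomial $\prod_l(X-\chi_{i,l}(\sigma))$. We take limits in $m$ along a fixed non-principal ultrafilter, modulo each power of the maximal ideal. Let $\mathfrak J$ be the limit of the $\mathfrak J_m$.

\smallskip\emph{Step 1: a map $\theta\colon B/\mathfrak J\to\Lambda'$.}
The determinant of $\rho^{(m)}$ gives a map $R_{Q_m}\to\Lambda/\varpi^m$. It kills $I^{\mathrm{st}}_{Q_m}$ by Proposition \ref{Family}(a). Indeed, each finite quotient of $\Lambda$ is a quotient of the image of $\Lambda$ at finitely many points of $\Sp A$.

A lift of $\rho^{(m)}(\Fr_i)$ is congruent to $h_i$ modulo $\varpi^j$. Since $j>2c'$, Hensel's lemma shows that its eigenvalues lie in $\Lambda'$, and its discriminant is a unit times $d_{h_i}$. Send the $\alpha_{i,l}$ to these eigenvalues, $u_i$ to $\varpi^{c'}/d_i$, and $y_{i,l}$ to $\varpi^{-j}s_i\alpha_{i,l}$. By (b), this defines a map $B/\mathfrak J_m\to\Lambda'/\varpi^m$. Let $\theta$ be the limit. We regard $x_1,x_2$ as points of $B/\mathfrak J$ through $\theta$. At both of them $y=0$ and $d_i\neq0$.

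\smallskip\emph{Step 2: the embedding dimension of $B/\mathfrak J$ at $x_1$ is at most $nq-l_0$, where $l_0=n[F^+:\Q]-1$.}
Since $d_i(x_1)\ne0$, the relations determine $\alpha,y,u$ from $z$ near $x_1$. So it suffices to bound the length of the tangent module of $R_{Q_m}/I_{Q_m}^{\mathrm{st}}$ at $\rho_1$, with values in $\cO/\varpi^b$, by $(nq-l_0)b+O(1)$. Here $m$ may be taken large in terms of $b$.

By \cite[\S2]{NT}, this module agrees, up to bounded length, with a Selmer group of $\ad\rho_1/\varpi^b$. The local conditions are semistable above $2$ and unrestricted at the other places of $S\cup Q_m$. Consider the map
\[ H^1(G_{F,S},\ad\rho_1(1))\to\cO^q,\qquad z\mapsto\bigl(\Tr(z(g_i)\rho_1(g_i))\bigr)_i. \]
Its kernel is saturated. If it were infinite, it would contain a class whose reduction modulo $\varpi^k$ is not killed by $\varpi^c$, contrary to \eqref{kill}. So the kernel is finite, and the dual Selmer groups have bounded length.

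Now apply the Greenberg--Wiles formula, as in \cite[\S3]{AHTW2}. The contributions to the coefficient of $b$ are $1$ from global invariants, $-n^2[F^+:\Q]$ from the infinite places, and $n$ from each $w_i$. By purity, the places above $2$ contribute $n(n-1)[F^+:\Q]$ and the other places of $S$ contribute $0$. The sum is $nq-l_0$.

\smallskip\emph{Step 3: the patched complex.}
For a representation $L$ of $\prod_{w\in Q_m}\GL_n(F_w)$, let $C(L)$ be the standard complex for the homology of the discrete group $\GL_n(F)$ with coefficients in
\[ \text{c-}\Ind_{K^{Q_m}}^{\GL_n(\A_F^{\infty,Q_m})}(\mathcal V^*)\otimes L, \]
localized at $\mathfrak m$. This is an exact functor of $L$. If $L$ is compactly induced from a level at $Q_m$, then $C(L)$ computes the homology of the corresponding locally symmetric space. That homology is dual to the cohomology in Theorem \ref{LGC}.

Let $C_m$ be the base change of $C(\bigotimes_iL_i)$ from $(\bigotimes_i\mathcal B_i/\varpi^m)[z]$ to its completion $B/\varpi^m$. By Lemma \ref{Lattice}, the reduction of $C_m$ modulo $\varpi$ is a derived base change of the homology complex of $X_K$. This base change is taken over the regular ring generated by $z$ and the spherical Hecke algebras at $Q_m$, which has dimension $nq+g$. So $C_m$ is perfect. Its minimal model lies in a fixed range of degrees, and has total rank at most
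\[ 2^{nq+g}\dim H_*(X_K,\mathcal V^*/\varpi). \]
This bound is independent of $m$. The minimal models therefore have a limit $C_\infty$, which is a perfect complex of $B$-modules. It has the following two properties.
\begin{enumerate}
\item[(i)] The support of $C_\infty[1/\varpi z_1]$ lies in $\mathrm{Spec}\,B/\mathfrak J$.
\item[(ii)] For $i=1,2$, the homology of $C_\infty\otimes^{\mathbb L}B/(y)$, completed at $x_i$, is the generalized eigenspace of $H_*(X_K,\mathcal V^*)[1/2]$ for the Hecke eigenvalues of $\rho_i$.
\end{enumerate}

For (i), note that multiplication by $\varpi^{qc'}$ on $C_m$ factors through the complex formed with $\bigotimes\Pi_i/\varpi^m$. That complex is a derived base change of the complex of $X_{K_1(Q_m)}$. In each degree, its homology has a filtration of bounded length by subquotients of Tor groups of $H_*(X_{K_1(Q_m)},\mathcal V^*/\varpi^m)$. By Theorem \ref{LGC}, a fixed power of $\varpi z_1\mathfrak J_m$ kills $H_*(C_m)$. A larger fixed power acts null-homotopically on the minimal model, and this passes to the limit.

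For (ii), Lemma \ref{Lattice} compares $C_m\otimes^{\mathbb L}B/(y)$ with the derived base change of the complex of $X_K$. There are maps in both directions with composites $\varpi^{2qc'}$, and they pass to the limit. At $x_1$ and $x_2$ the discriminants are invertible, so adjoining $\alpha$ and $u$ does not change completed local rings. Finally, the limit map $\cO[[z]]\to R_\emptyset$ is onto. So the limits of the $z_s$ distinguish the group determinants of $G_{F,S}$.

\smallskip\emph{Step 4: conclusion.}
Let $\widehat C$ be the completion of $C_\infty[1/2]$ at $x_1$. By (ii), the homology of $\widehat C\otimes^{\mathbb L}B/(y)$ is the contribution of $\pi$. It is finite-dimensional and non-zero, and lies in $l_0+1$ consecutive degrees. This follows from Franke's theorem and the Borel--Wallach computation; see \cite[\S2.4]{ACC}. So $\widehat C$ is perfect over $E[[y]]$. By \cite[Lemma 6.2]{CG}, its support has dimension at least $nq-l_0$.

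We have $z_1(x_1)\ne0$. By (i) and Step 2, the local ring of $B/\mathfrak J$ at $x_1$ is therefore regular, and the support of $C_\infty$ contains its whole spectrum. Hence the annihilator of $H_*(C_\infty)$ maps to zero in the localization of $\Lambda'$ at $x_1$. Since $\Lambda'$ is a domain, it maps to zero in $\Lambda'$.

Thus $x_2$ lies in the support of $C_\infty$. Since $y(x_2)=0$, Nakayama's lemma and (ii) show that the eigenvalues of $\rho_2$ occur in $H^*(X_K,\mathcal V)[1/2]$. As $\rho_2$ is irreducible, Franke's theorem shows that they come from a cuspidal representation. Solvable descent completes the proof of Theorem \ref{Lifting}.\qed

\section{Proof of Theorem \ref{Main}}

\subsection{Auxiliary modular forms}

\begin{lem}\label{Seed}
Let $M_0$ be a totally real field in which $2$ splits completely. Let $\Sigma$ be a non-empty finite set of finite places. There is a non-CM Hilbert newform of parallel weight $4$ whose $2$-adic representation has pro-$2$ image, and has $N\neq0$ exactly at $\Sigma$.
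\end{lem}

\begin{proof}
Only finitely many CM quadratic extensions of $M_0$ have more units than $M_0$. Choose a place $v_2\notin\Sigma$ of large residue characteristic which is inert in all of them. Choose another odd place $v_3\notin\Sigma$ whose quadratic residue character agrees with that of $v_2$ on $\cO_{M_0}^\times$. Let $D$ be the definite quaternion algebra ramified at $\Sigma$ and, if parity requires it, at one more place $v_1$ of norm $q_1\equiv3\pmod4$.

Let the level $U$ be Iwahori at $v_2,v_3$ and maximal elsewhere. Define a character $\vartheta$ of $U$ as follows. At $v_2$ and $v_3$, it is the quadratic character of the lower right entry. At $v_1$, it is a character of order $4$ of $\F_{q_1^2}^\times/\F_{q_1}^\times$. Put $\mathcal W=\vartheta\otimes\bigotimes_{v\mid2}\mathrm{Sym}^2\cO^2$.

By the choice of $v_2$, all the stabilizers $D^\times\cap gUg^{-1}$ equal $\cO_{M_0}^\times$. This group acts trivially on $\mathcal W$. So forming algebraic modular forms is exact on subquotients of $\mathcal W$. The trivial representation is a constituent of $\mathcal W/\varpi$, whether or not $D$ ramifies above $2$. Hence the eigenvalues of the constant function modulo $\varpi$ lift to an eigenform with coefficients in $\mathcal W$.

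Its Jacquet--Langlands transfer has trivial residual semisimplification. It is special at $\Sigma$, supercuspidal at $v_1$, and principal series elsewhere. It is not CM because $\Sigma\ne\emptyset$. The assertion on $N$ is local-global compatibility for Hilbert modular forms.
\end{proof}

\subsection{Proof of Theorem \ref{General}}

We first choose an automorphic representation $V'$ of $G_\Q$. It will have pro-$2$ image, and the same dimension and Hodge--Tate weights as $V$.

If $d=3$, let $D$ be the product of the primes where the monodromy of $V$ has rank two. Let $V'=\mathrm{Sym}^2H^1$ of an elliptic curve over $\Q$ with $j=(1+256D)^3/D$. This curve has a rational point of order two and no CM. It is potentially multiplicative exactly at the primes dividing $D$.

If $d=2$, let $V'$ come from a non-CM newform of weight $3$ and level $2^b$. Such forms exist for large $b$, since the number of newforms grows like $4^b$ and only $O(2^b)$ of them are CM. The image is pro-$2$ by Tate's theorem on mod $2$ representations unramified outside $2$. The nebentypus is odd, so the form is not special at $2$. Thus $V'$ has $N=0$ everywhere.

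Choose a totally real cyclic field $L_0$ of degree $12$ in which $2$ splits completely, as does each prime where the monodromy of $V$ has rank one. Let $M_0\subset M_1$ be its subfields of degrees $3$ and $6$. Above each prime of rank one monodromy, choose two places of $M_0$ if $d=3$, and all three if $d=2$. Let $r_g$ be the representation given by Lemma \ref{Seed} for this set of places. Then
\begin{equation}\label{types}
V'\otimes\Ind_{M_0}^\Q r_g\ \text{ and }\ V^{\oplus6}\ \text{ have the same monodromy type at every prime.}
\end{equation}

Index the $2$-adic embeddings of $L_0$ by $k\in\Z/12$, compatibly with the Galois action. Those of $M_1$ and $M_0$ are then indexed by $k\bmod 6$ and $k\bmod 3$. Let $r_{g,k}$ be the restriction of $r_g$ at the $k$-th place above $2$.

Put $F=\Q(\sqrt{-1})$ and $K=\Q_2(\sqrt{-1})$. Let $\chi$ and $\eta$ be crystalline characters of $G_K$ with labelled Hodge--Tate weights $(1,-1)$ and $(3,0)$. Choose them pure, of weights $0$ and $3$. Since $K/\Q_2$ is ramified, $\chi$ is balanced. The representations
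\[ r_1=V'\otimes\bigoplus_{k=0}^2r_{g,k}\,\chi^{6(k-1)},\qquad r_2=V\otimes(\eta\oplus\eta\chi^{-3})\otimes(\chi^{-6}\oplus1\oplus\chi^6) \]
satisfy the hypotheses of Proposition \ref{Local}. Fix $h\geq9$ for which its conclusion holds.

List $\{0,\pm6\}+\{\pm h\}$ as $m'_0<\dots<m'_5$, and list $\{\pm\frac32\}+\{0,\pm6\}+\{\pm h\}$ as $m_0<\dots<m_{11}$. Put $M=M_1F$ and $L=L_0F$. Choose $2$-adic algebraic Hecke characters $\psi_1$ of $M$ and $\psi_2$ of $L$. We prescribe their Hodge--Tate weights at the two embeddings above $k$ to be $\pm m_k'$ and $\frac32\pm m_k$ respectively, with signs as for $\chi$. After twisting by Teichm\"uller lifts, both are residually trivial. Put
\[ \rho_1=V'\otimes\Ind_M^F(r_g\otimes\psi_1),\qquad\rho_2=V\otimes\Ind_L^F\psi_2. \]
We check the hypotheses of Theorem \ref{Lifting}.

\smallskip\emph{Hypothesis (2).} Both semisimplified reductions consist of $4d$ copies of the regular representation of $\mathrm{Gal}(M_0F/F)$.

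\smallskip\emph{Hypothesis (3).} Both representations are pure of weight $5$. At odd places, use \eqref{types} and Lemma \ref{Link}(3). At $2$, the representation $\rho_i$ is obtained from $r_i\otimes(\chi^h\oplus\chi^{-h})$ by twisting summands by potentially unramified characters. Use Proposition \ref{Local} and Lemma \ref{Link}.

\smallskip\emph{Hypothesis (4).} Write $\rho_i=\Ind_{F'}^F(W\otimes\psi)$, where $(F',W,\psi)$ is $(M,V'\otimes r_g,\psi_1)$ or $(L,V,\psi_2)$. The fields $F'$ and $F_\infty$ are disjoint over $F$.

On $G_{F'_\infty}$, the representations $V$, $V'$ and the conjugates of $r_g$ have semisimple Lie algebras. The Lie algebra of $V'$ shares no quotient with that of the conjugates of $r_g$, because the adjoint representations have different Hodge--Tate weights. In particular, $W$ is irreducible on $G_{F'_\infty}$.

Let $\Delta$ be a subgroup of $\mathrm{Gal}(F'/F)$. The sums of the $m_k$, or of the $m_k'$, over distinct cosets of $\Delta$ are distinct, since the lists are increasing. So the products of the conjugates of $\psi$ over two distinct cosets have a quotient with non-parallel Hodge--Tate weights. This quotient has infinite order on $G_{F'_\infty}$. Taking $\Delta=1$ and comparing determinants, we see that the conjugates of $W\otimes\psi$ are distinct on $G_{F'_\infty}$. Mackey's criterion gives irreducibility.

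Let $x\in G_{F_\infty}$ generate a subgroup $\Delta$ of order $o$ in $\mathrm{Gal}(F'/F)$. The eigenvalues of $\rho_i(x)$ are all the $o$-th roots of the eigenvalues of $(W\otimes\psi)^\sigma(x^o)$, where $\sigma$ runs through the cosets of $\Delta$. We make these distinct by arbitrarily small changes of $x$.

First we make the eigenvalues of each $W^\sigma(x^o)$ distinct. For $W=V$ this follows from Zariski density. For $W=V'\otimes r_g$, consider the three conjugates of the projectivization of $r_g$. Either their joint image is Zariski dense in $\mathrm{PGL}_2^3$, or they are all isomorphic and extend to $G_\Q$. In both cases a generic small change makes the eigenvalues of each $r_g^\sigma(x^o)$ distinct. We then move $x$ within the common kernel of the $r_g^\sigma$. This varies the eigenvalue ratios of $V'(x)$, so it achieves our aim.

Finally, move $x$ within the common kernel of the $W^\sigma$. The quotient characters above still have infinite order on this kernel, because a semisimple Lie algebra has no abelian quotient. So a generic change separates the eigenvalues which belong to different cosets.

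\smallskip\emph{Hypothesis (1).} We apply the tensor product liftings \cite{KS,Ra}, and cyclic base change and induction \cite{AC}. They attach an isobaric representation to $\rho_1$. It is regular algebraic, because the Hodge--Tate weights of $\rho_1$ are distinct. It is cuspidal, because $\rho_1$ is irreducible.

\smallskip
By Theorem \ref{Lifting}, $\rho_2$ is automorphic. The corresponding cuspidal representation is fixed by twisting by the characters of $\mathrm{Gal}(L/F)$. By \cite{AC}, applied one prime degree at a time, it is induced from a cuspidal representation over $L$. The latter is regular algebraic up to twist, and its Galois representation is a conjugate of $V|_{G_L}\otimes\psi_2$; compare \cite[Lemma 2.2.4]{BLGGT}. So $V|_{G_L}$ is automorphic. Solvable descent proves Theorem \ref{General}.\qed

\subsection{Existence of $\pi_a$ and local-global compatibility}

For $a=2$, Theorem \ref{Main} follows from \cite[Theorem 1.2 and Remark 3.1]{IKM} after a quadratic twist. The case $a=-2$ follows by duality.

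Let $a\ne\pm2$. By Corollary \ref{Cases} and Theorem \ref{General}, there is a regular algebraic isobaric representation $\pi_a$ which matches $\rho_{a,2}$ at almost all primes. It is cuspidal exactly when $\rho_{a,2}$ is irreducible. In either case, $\pi_a\otimes|\det|$ is an isobaric sum of unitary cuspidal representations.

We now follow \cite[\S5.3]{IKM}. Given $p$, choose $\ell\neq p$. By Proposition \ref{Prop}(2) and Chebotarev, the semisimplification of $\rho_{a,\ell}$ is attached to $\pi_a$. By Varma's theorem \cite{Va}, the two sides of Theorem \ref{Main}(1) have the same semisimplification.

The representation $\pi_{a,p}\otimes|\det|$ is therefore unitary and generic, with Frobenius eigenvalues of integral weight. Hence it is tempered, and its parameter is pure. By \cite[Lemma 1.4]{TY}, the two sides agree, including the monodromy operators. Proposition \ref{Prop}(2) extends this to every $\ell$, including $\ell=p$. This proves Theorem \ref{Main}(1). The corollary follows from this and the standard theory of $L$-functions for $\GL_3$.

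\subsection{Cuspidality}

If $\rho_{a,2}$ is irreducible, the Zariski closure of its image contains $\SL_3$. Then $\pi_a$ is cuspidal and is not a twist of its dual.

Let $a\equiv\pm2\pmod5$. The Frobenius polynomial at $5$ is then that of $\rho_{\pm2,2}$. It has no root equal to $5$ times a root of unity, by \cite[Remark 3.12]{vGT}; see also \cite[\S1.3]{IKM}. By Corollary \ref{Cases}, $\rho_{a,2}$ is irreducible.

In particular, the arithmetic monodromy group of the lisse sheaf on the $a$-line contains $\SL_3$. The geometric monodromy group is normal in it. If it were central, the projectivization of $\rho_{a,2}$ would not depend on $a$. But $\rho_{3,2}$ has $N\ne0$ at $13$, whereas $\rho_{2,2}$ is unramified there. So the geometric monodromy group contains $\SL_3$. Its $2$-adic Lie algebra is semisimple, by Deligne's theorem.

By the open image theorem of Cadoret--Tamagawa \cite{CT}, the image of $\rho_{a,2}$ is open in the image of the arithmetic fundamental group for all but finitely many $a\in\Q^\times$. For these $a$, the representation $\rho_{a,2}$ is irreducible. This proves Theorem \ref{Main}(2).\qed

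\begin{thebibliography}{99}
\bibitem{AHTW1} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem{AHTW2} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem{Al} P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{ACC} P.~Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Princeton, 1989.
\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
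\bibitem{BLL} R.~Bartlett, B.~Le Hung, B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.
\bibitem{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ and $Sp_{2n}$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{CT} A.~Cadoret, A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012).
\bibitem{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Co} P.~Colmez, \emph{Une construction de $B_{\mathrm{dR}}^+$}, Rend. Semin. Mat. Univ. Padova 128 (2012).
\bibitem{Con} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).
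\bibitem{DT} A.~Dotto, J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem{FKP} N.~Fakhruddin, C.~Khare, S.~Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem{vGT} B.~van Geemen, J.~Top, \emph{A non-selfdual automorphic representation of $\GL_3$ and a Galois representation}, Invent. Math. 117 (1994).
\bibitem{vGKTV} B.~van Geemen, W.~van der Kallen, J.~Top, A.~Verberkmoes, \emph{Hecke eigenforms in the cohomology of congruence subgroups of $\SL(3,\Z)$}, Experiment. Math. 6 (1997).
\bibitem{Ha} M.~Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, Progr. Math. 270 (2009).
\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor, J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
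\bibitem{He} B.~Hevesi, \emph{Local-global compatibility at $p\neq\ell$ for torsion automorphic forms}, arXiv:2606.31698.
\bibitem{IKM} T.~Ito, T.~Koshikawa, Y.~Mieda, \emph{Galois representations associated with a non-selfdual automorphic representation of $\GL(3)$}, arXiv:1811.11544.
\bibitem{KS} H.~Kim, F.~Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).
\bibitem{Ki1} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).
\bibitem{Ki2} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Ma} K.~Matsumoto, \emph{On the potential automorphy and the local-global compatibility for the monodromy operators at $p\neq l$ over CM fields}, arXiv:2312.01551.
\bibitem{Mi} K.~Miagkov, \emph{Potential automorphy of certain non self-dual 3-dimensional Galois representations}, arXiv:2405.02970.
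\bibitem{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pa} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{Ra} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).
\bibitem{Sc} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{SW} C.~Skinner, A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem{TY} R.~Taylor, T.~Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Va} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$}, Forum Math. Sigma 12 (2024).
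\end{thebibliography}
\end{document}
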